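\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\def\Q{\mathbf Q}
\def\Z{\mathbf Z}
\def\R{\mathbf R}
\def\F{\mathbf F}
\def\T{\mathbf T}
\def\Of{\mathcal O}
\def\C{\mathcal C}
\def\M{\mathcal M}
\def\E{\mathcal E}
\def\Nm{\mathrm{Nm}\,}
\def\Av{\mathop{\mathbf E}\nolimits}
\def\m{\mathfrak m}
\def\q{\mathfrak q}
\def\p{\mathfrak p}
\def\eps{\varepsilon}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}

\begin{document}

\title{On the Frequency of Ramification of Hecke Algebras\\ at Eisenstein Primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $p$ be an odd prime, and let $N$ be a prime such that $p$ divides the
numerator of $(N-1)/12$. Write $\T^0$ for the $p$-Eisenstein completion of the
cuspidal Hecke algebra of weight two and level $\Gamma_0(N)$, and $g_p$ for its
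rank over $\Z_p$. Mazur (\cite{mazur}, p.~140) asked what can be said in general
about $g_p$. If $p$ divides the numerator exactly once, then $g_p$ equals the
ramification degree $e_p$ of the field $K_f/\Q_p$ generated by the coefficients
of an Eisenstein cuspidal eigenform $f$.

Calegari and Emerton \cite{CE} related these numbers to class groups. They
proved that $e_3=1$ exactly when $\Q(\sqrt{-3},N^{1/3})$ has cyclic $3$-class
group. For $p\ge5$ they proved one implication: if $\Q(N^{1/p})$ has cyclic
$p$-class group, then $e_p=1$. How often is $e_p=1$? And how far is their
sufficient condition from being necessary? In this paper we answer both
questions, unconditionally, for $p\le7$.

Densities below are natural densities relative to the indicated set of primes.

\begin{theorem}\label{thm:rank}
Let $p\le7$ be an odd prime. Among the primes $N$ for which $p$ divides the
numerator of $(N-1)/12$, those with $g_p=1$ have density $1-1/p$. The same holds
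within every arithmetic progression containing infinitely many such $N$. In
particular, among the $N$ for which $p$ divides the numerator exactly once, the
extension $K_f/\Q_p$ is ramified with density $1/p$.
\end{theorem}

The main case is $p=7$. This is the first prime at which the converse to the
theorem of Calegari and Emerton is false; Lecouturier \cite{lec1} gave the
counterexample $N=337$. We show that the converse fails for a positive proportion
of levels.

\begin{theorem}\label{thm:class}
\begin{itemize}
\item[(i)] Let $N$ range over the primes congruent to $1$ modulo $7$, and let $A$
be the $7$-class group of $\Q(N^{1/7})$. The three possibilities
$$A\text{ cyclic and }g_7=1,\qquad A\text{ non-cyclic and }g_7=1,\qquad
A\text{ non-cyclic and }g_7\ge2$$
occur with densities $36/49$, $6/49$ and $1/7$ respectively.
\item[(ii)] Let $N$ range over the primes congruent to $1$ modulo $9$. The
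$3$-class group of $\Q(\sqrt{-3},N^{1/3})$ is cyclic with density $2/3$.
\end{itemize}
\end{theorem}

Earlier work on $g_p$ gives criteria for an individual $N$. Merel \cite{merel}
found an elementary criterion for $g_p\ge2$, and Lecouturier \cite{lec2} found
one for $g_p\ge3$; see \cite{LMP} for new proofs of both. Wake and
Wang-Erickson \cite{WWE} expressed $g_p$ in terms of Massey products. They also
suggested (\cite{WWE}, \S1.7) that $g_p=d$ should hold with density $(p-1)/p^d$.
Theorem~\ref{thm:rank} confirms this for $d=1$ and $p\le7$. Part~(ii) of
Theorem~\ref{thm:class} was predicted, and posed as an open problem, in
\cite{AGKNS}, where the corresponding statement for $N\equiv4,7\pmod9$ is proved.

We now state the criteria that we use. For $p\ge5$ and odd $i$ with
$1\le i\le p-4$, put, following \cite{lec1},
$$M_i=\prod_{k=1}^{N-1}\prod_{a=1}^{k-1}k^{a^i}.$$
For $p=3$, put $M_1=\left(\frac{N-1}{3}\right)!$. The following are known.
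\begin{itemize}
\item[(A)] One has $g_p=1$ if and only if $M_1$ is not a $p$th power modulo $N$.
This is Merel's criterion; for the present form see \cite{SS}, \S1.1 when
$p\ge5$, and \cite{CE}, Theorem~1.3 and \S5 when $p=3$.
\item[(B)] If $p=3$, then $\Q(\sqrt{-3},N^{1/3})$ has cyclic $3$-class group if
and only if $M_1$ is not a cube modulo $N$ (\cite{CE}, Theorem~1.3).
\item[(C)] If $p=7$, then $\Q(N^{1/7})$ has cyclic $7$-class group if and only
if neither $M_1$ nor $M_3$ is a seventh power modulo $N$ (Schaefer and Stubley
\cite{SS}, Theorem~1.1.4).
\end{itemize}
Let $q=9,5,7$ according as $p=3,5,7$, so that the condition on $N$ reads
$N\equiv1\pmod q$, and let $K=\Q(\zeta_q)$. Both theorems follow from (A)--(C)
and the next result, in which the symbol is the $p$th power residue symbol of $K$.

\begin{theorem}\label{thm:equi}
If $p=3$ or $5$, let $M=M_1^u$ with $0<u<p$. If $p=7$, let $M=M_1^uM_3^v$ with
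$0\le u,v<7$ not both zero. There is a constant $c>0$ such that, for any fixed
integers $a$ and $F\ge1$,
$$\sum_{\substack{N\le X\text{ prime}\\ N\equiv1\ (q),\ N\equiv a\ (F)}}\ 
\sum_{\p\mid N}\leg{M}{\p}\ll X^{1-c}.$$
\end{theorem}

Here is an outline of the method. If $\p=(\pi)$, then $(M/\p)$ is essentially a
product of \emph{spins} $(\sigma\pi/\pi)$, in the sense of Friedlander, Iwaniec,
Mazur and Rubin \cite{FIMR}. When $p=7$, Merel's invariant involves two different
spins. The sieve of \cite{FIMR} reduces the problem to a bilinear estimate, which
is standard, and a linear one. For the latter, the idea of \cite{FIMR} is that a
spin becomes a shifted character along a line $\alpha+\Z$. Koymans and Milovic
\cite{KM} treated products of quadratic spins in this way, assuming a conjecture
on short character sums. For $p=7$ the length of these sums is the twelfth root of
the modulus, far below the range of Burgess's bound.

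We avoid that conjecture in three steps. First, we use lines in many directions.
This lets us restrict to lines on which the moduli have large smooth divisors.
Second, we produce such divisors for both spins at once, using the fact that one
of the two automorphisms fixes $\sqrt{-7}$. Third, we remove the two remaining
factors of the modulus by regarding each line as an edge joining them in a
bipartite graph. These factors cancel around closed walks, leaving character sums
to smooth moduli.

We do not obtain the density for $p\ge11$. Merel's invariant then involves
$(p-3)/2\ge4$ spins, and our argument handles at most two. Nor do we separate
the cases $g_p=2,3,\ldots$ from one another.

Section~\ref{sec:jacobi} expresses the $M_i$ in terms of spins.
Sections~\ref{sec:weights} and~\ref{sec:lines} establish the linear estimate.
The theorems are deduced in Section~\ref{sec:primes}, and
Section~\ref{sec:ex} contains examples.

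\section{Some Jacobi sum calculations}\label{sec:jacobi}

From now on $p\in\{3,5,7\}$. Write $\zeta=\zeta_q$, $\zeta_p=\zeta^{q/p}$,
$\Of=\Z[\zeta]$ and $n=[K:\Q]\in\{4,6\}$. The ring $\Of$ is a principal ideal
domain. Let $\sigma_a$ be the automorphism $\zeta\mapsto\zeta^a$, and let $\Nm$
denote the absolute norm. Power residue symbols are taken to be zero when their
entries are not coprime. They satisfy
$$\leg{\sigma_a\alpha}{\sigma_a\beta}=\leg\alpha\beta^a,\qquad \leg{-1}{\beta}=1.$$
We use the reciprocity law in the following form. If $x\in\Of$ is prime to $p$,
if $0\ne\omega\in\Of$, and if $\mathfrak w$ is the prime-to-$p$ part of the ideal
$(\omega)$, then
\begin{equation}\label{eq:rec}
\leg{\omega}{x}=\epsilon(\omega,x)\leg{x}{\mathfrak w},
\end{equation}
where $\epsilon$ is the Hilbert symbol at the prime above $p$. Local units
congruent to $1$ modulo $p^3$ are $q$th powers. So if an argument of $\epsilon$
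is prime to $p$, only its class modulo $p^3$ matters. When $q=9$, all of this
also holds for the ninth power residue symbol.

Let $\pi\in\Of$ have prime norm $N\ne p$; thus $N\equiv1\pmod q$. Define
$\log x\in\F_p$ by $(x/\pi)=\zeta_p^{\log x}$, and put $s_a=\log\sigma_a\pi$ for
$a\not\equiv1\pmod q$. For two functions of $\pi$, write $A\approx B$ if $A-B$
depends only on $\pi$ modulo $p^3$. Reciprocity gives
\begin{equation}\label{eq:flip}
s_a\approx a\,s_{1/a}.
\end{equation}

\begin{prop}\label{prop:spin}
If $p=3$ or $5$, then $\log M_1\approx s_2$. If $p=7$, then
$$\log M_1\approx4s_2+3s_3,\qquad\log M_3\approx5s_3.$$
\end{prop}

The link between the $M_i$ and Gauss sums is due to Lecouturier \cite{lec1}; see
also \cite{SS}. For $p=3$ the starting point is a congruence recorded in
\cite{CE} and attributed there to Elkies. We give a direct proof.

\begin{proof}
Put $h=(N-1)/p$ and $\gamma_a=\log\,(ah)!$ for $0\le a\le p$, so that
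$\gamma_0=\gamma_p=0$. For $a,b\ge1$ with $a+b<p$, consider the Jacobi sum
$$J=\sum_{x\in\F_N\setminus\{0,1\}}\leg x\pi^{-a}\leg{1-x}\pi^{-b}\in\Z[\zeta_p].$$
The classical properties of $J$ (see \cite{BEW}) include
\begin{equation}\label{eq:jac}
J\bar J=N,\qquad J\equiv-1\pmod{(1-\zeta_p)^2},\qquad
J\equiv\pm\frac{((a+b)h)!}{(ah)!\,(bh)!}\pmod\pi .
\end{equation}

Suppose first that $p=5$ or $7$. By Stickelberger's theorem,
$$J=u\prod_{t=1}^{p-1}(\sigma_t^{-1}\pi)^{\nu_t},\qquad
\nu_t=\left\lfloor\frac{(a+b)t}p\right\rfloor-\left\lfloor\frac{at}p\right\rfloor
-\left\lfloor\frac{bt}p\right\rfloor,$$
for a unit $u$. We have $\nu_1=0$ and $\nu_t+\nu_{p-t}=1$. Hence $u\bar u=1$, and
$u$ is a root of unity. By~(\ref{eq:jac}) it is determined by $\pi$ modulo $p$.
Since $\log\zeta=h\approx0$, we get $\log u\approx0$. Thus
$\gamma_{a+b}-\gamma_a-\gamma_b\approx\sum_{t\ge2}\nu_ts_{1/t}$. Taking $b=1$ and
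using induction on $a$, we obtain
\begin{equation}\label{eq:gamma}
\gamma_a\approx a\gamma_1+\sum_{t=2}^{p-1}\lfloor at/p\rfloor\,s_{1/t}
\qquad(1\le a\le p-1).
\end{equation}

Put $P_i(k)=\sum_{a=1}^{k-1}a^i\in\F_p$. The sums $\sum_{a=1}^{p-1}a^i$ and
$\sum_{a=1}^{p-1}a^{i+1}$ both vanish in $\F_p$. So $P_i$ has period $p$, and
$\sum_{a=1}^pP_i(a)=0$. As $ph\equiv-1\pmod N$, we have for $1\le a\le p$
$$\prod_{j=0}^{h-1}(a+pj)\equiv(-p)^h\,\frac{(ah)!}{((a-1)h)!}\pmod N.$$
Partial summation and~(\ref{eq:gamma}) now give
$$\log M_i=\sum_{a=1}^pP_i(a)(\gamma_a-\gamma_{a-1})=-\sum_{a=1}^{p-1}a^i\gamma_a
\approx-\sum_{t=2}^{p-1}\Big(\sum_{a=1}^{p-1}a^i\lfloor at/p\rfloor\Big)s_{1/t}.$$
For $p=5$ this reads $\log M_1\approx-3s_2-2s_3$. For $p=7$ it reads
\begin{equation}\label{eq:seven}
\log M_1\approx s_2+s_3-s_4-s_5,\qquad\log M_3\approx3s_2-s_3+s_4-3s_5.
\end{equation}
By~(\ref{eq:flip}), $s_3\approx3s_2$ when $p=5$, while $s_4\approx4s_2$ and
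$s_5\approx5s_3$ when $p=7$. The stated formulas follow.

Now let $p=3$, and take $a=b=1$. By~(\ref{eq:jac}) and Wilson's theorem,
$J\equiv\pm(h!)^{-3}\pmod\pi$. As $J\in\Z[\zeta_3]$ has norm $N$ and is prime to
$\pi$, we have $J=u\,\sigma_2\pi\,\sigma_5\pi\,\sigma_8\pi$, where $u$ is a sixth
root of unity determined by $\pi$ modulo $3$. Define
$\mathrm{Log}\,x\in\Z/9$ using the ninth power residue symbol, so that it reduces
to $\log x$ modulo $3$, and put $S_a=\mathrm{Log}\,\sigma_a\pi$. Since
$\mathrm{Log}\,\zeta_3=h\approx0$, we find
$$-3\,\mathrm{Log}\,h!\approx S_2+S_5+S_8.$$
The analogue of~(\ref{eq:flip}) gives $S_5\approx5S_2$ and $S_8\approx-S_8$,
whence $S_8\approx0$. Therefore $3\,\mathrm{Log}\,h!\approx3S_2$, which says that
$\log M_1\approx s_2$.
\end{proof}

\section{Producing large smooth divisors}\label{sec:weights}

Let $S=\{\sigma_2\}$ if $p=3$ or $5$, and let $S$ be any non-empty subset of
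$\{\sigma_2,\sigma_3\}$ if $p=7$. Fix integers $0<c_\sigma<p$ for $\sigma\in S$.
For $\alpha\in\Of$ prime to $p$, set
$$\Phi(\alpha)=\prod_{\sigma\in S}\leg{\sigma\alpha}{\alpha}^{c_\sigma}.$$
Give $K\otimes\R$ its usual Euclidean norm. In any Euclidean space, $B(R)$ denotes
the ball of radius $R$ about the origin. This section and the next are devoted to
the following estimate.

\begin{theorem}\label{thm:linear}
There is an $\eta>0$ with the following property. Let $m\le H^\eta$ be a positive
multiple of $p^3$, let $\rho\in\Of$ be prime to $p$, and let $\C\subset B(H)$ be
convex. Then
$$\sum_{\alpha\in\C\cap\Of,\ \alpha\equiv\rho\ (m)}\Phi(\alpha)\ll H^{n-\eta},$$
with an absolute implied constant.
\end{theorem}

We may assume that $H=Q^{30}$ for a large integer $Q$. We write $A\lesssim B$ if
$A\ll_\eps H^\eps B$ for every $\eps>0$, and we write $\Av$ for an average. Put
$$\Delta=Q^\kappa,\qquad Y=Q^{89/3}=HQ^{-1/3},\qquad r_0=1+33n/2.$$
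Here $\kappa>0$ is a sufficiently small absolute constant; exponents written
$O(1)$ do not depend on it. We will take $\eta\le\kappa/30$, so that $m\le\Delta$.

If $S=\{\sigma\}$, put $r_\sigma=r_0$. If $|S|=2$, in which case $p=7$ and
$r_0=100$, put
$$r_{\sigma_3}=89,\qquad r_{\sigma_2}=110.$$
Let $n_\sigma$ be the degree of the fixed field $K^\sigma$. It equals $2$ if $p=7$
and $\sigma=\sigma_2$, and $1$ otherwise. In every case
\begin{equation}\label{eq:level}
Q^{r_\sigma}\le Y^{n-n_\sigma}.
\end{equation}
Let $r=\sum r_\sigma$, and partition $\{1,\ldots,r\}$ into sets $I_\sigma$ of size
$r_\sigma$. Let $\M_\sigma$ be the set of ideals $\m=\prod_{i\in I_\sigma}\q_i$,
where $\q_i$ is a prime ideal whose norm is a rational prime in
$(2^iQ,2^{i+1}Q]$. By the prime ideal theorem,
$|\M_\sigma|\asymp(Q/\log Q)^{r_\sigma}$. Note that $\Of/\m=\Z/\Nm\m$, and that
$\m$ is prime to $\sigma^{-1}\m$.

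Given a \emph{direction} $\delta\in\Of$ with $0<|\delta|\le\Delta$, define
$$\omega_\sigma(\alpha)=\alpha\,\sigma\delta-\delta\,\sigma\alpha,\qquad
W_\sigma(\alpha)=\frac1{|\M_\sigma|}
\sum_{\m\in\M_\sigma,\ \m\mid\omega_\sigma(\alpha)}\Nm\m .$$
Let $W^*_\sigma(\alpha)$ equal $W_\sigma(\alpha)$ if $\omega_\sigma(\alpha)\ne0$,
and $0$ otherwise. Our weight is
$$W^\delta=\prod_{\sigma\in S}W_\sigma^*.$$
It is invariant under translation by $\delta$. The divisor bound shows that
$W_\sigma^*(\alpha)\lesssim1$ for $|\alpha|\le H^{O(1)}$.

We will show that $W^\delta$ has mean $1$, and then that its average over
suitable directions is close to $1$ at almost every point. We begin with a
standard lattice point estimate, which we shall sum over a family of lattices in
the manner of Daniel \cite{daniel}.

\begin{lemma}\label{lem:lattice}
Let $\Lambda$ be a lattice in $\R^d$, let $0<Y\le R$, and let $\C\subset B(R)$ be
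convex. For every $x\in\R^d$,
$$|\C\cap(x+\Lambda)|-\frac{\mathrm{vol}\,\C}{\det\Lambda}
\ll_d(R/Y)^{d-1}\,|\Lambda\cap B(Y)|.$$
\end{lemma}

\begin{proof}
Let $\lambda_1\le\cdots\le\lambda_d$ be the successive minima. Then
$\det\Lambda\asymp\prod\lambda_i$, and $\Lambda$ has a basis $(b_i)$ with
$|\sum x_ib_i|\asymp\sum|x_i|\lambda_i$. We claim that the left side is
$O(\prod_{i<d}(1+R/\lambda_i))$. If $\lambda_d\le R$, this holds because
$O(R^{d-1}\lambda_d/\det\Lambda)$ fundamental cells meet the boundary of $\C$. If
$\lambda_d>R$, it holds for each of the two terms separately. Finally,
$$\prod_{i<d}(1+R/\lambda_i)\le(R/Y)^{d-1}\prod_{i\le d}(1+Y/\lambda_i)
\ll(R/Y)^{d-1}|\Lambda\cap B(Y)|.\qedhere$$
\end{proof}

\begin{lemma}\label{lem:mean}
Let $\Gamma\subset\Of$ be a subgroup of index $O(\Delta^n)$, let $\alpha_0\in\Of$,
and let $\C\subset B(H)$ be convex. Then
$$\sum_{\alpha\in\C\cap(\alpha_0+\Gamma)}(W^\delta(\alpha)-1)\ll H^nQ^{-1/13}.$$
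\end{lemma}

\begin{proof}
Let $g=[\Of:\Gamma]$. Split $\alpha_0+\Gamma$ into $\Delta^{O(1)}$ cosets of
$g\delta\Of$. On one of them write $\alpha=\alpha_1+g\delta\beta$ with
$|\alpha_1|\le\Delta^{O(1)}$, and regard all the weights as functions of
$\beta\in\Of$. Then $\beta$ ranges over a convex set $\C'\subset B(R)$, where
$R=H\Delta^{O(1)}$. As $\kappa$ is small, it suffices to show that the sum over
$\beta$ is $\lesssim\Delta^{O(1)}H^nQ^{-1/12}$.

We have
$$\omega_\sigma(\alpha)=\omega_\sigma(\alpha_1)+g\,\delta\,\sigma\delta\cdot
(\beta-\sigma\beta).$$
The factor $g\,\delta\,\sigma\delta$ is prime to every $\m\in\M_\sigma$, since
$g$ and $\Nm\delta$ are less than $Q$. The map $\beta\mapsto\beta-\sigma\beta$
takes $\Of$ onto $\Of/\m$, by the Chinese remainder theorem. So the condition
$\m\mid\omega_\sigma(\alpha)$ defines a coset of the lattice
$$\Lambda_\m=\{\beta\in\Of:\beta\equiv\sigma\beta\pmod\m\},$$
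which has index $\Nm\m$. A point of $B(Y)$ outside $K^\sigma$ lies in
$\lesssim1$ of these lattices. Hence, by~(\ref{eq:level}),
$$\sum_{\m\in\M_\sigma}|\Lambda_\m\cap B(Y)|\lesssim
Y^n+|\M_\sigma|Y^{n_\sigma}\ll Y^n.$$
Lemma~\ref{lem:lattice}, applied to each $\Lambda_\m$ and to $\Of$, gives
$\sum_{\beta\in\C'}(W_\sigma-1)\lesssim R^{n-1}Y$. The zeros of $\omega_\sigma$ lie
in an affine subspace of dimension $n_\sigma$, and so
\begin{equation}\label{eq:star}
\sum_{\beta\in B(2R)}|W_\sigma-W_\sigma^*|\ll Q^{r_\sigma}R^{n_\sigma}\le R^{n-1}Y.
\end{equation}
Thus $\sum_{\beta\in\C'}(W^*_\sigma-1)\lesssim R^{n-1}Y$ for each $\sigma\in S$.
This proves the lemma if $|S|=1$.

Suppose now that $|S|=2$, and write $\sigma=\sigma_3$ and $\tau=\sigma_2$. By what
has just been shown for $\tau$, it remains to bound
$$\Sigma=\sum_{\beta\in\C'}W_\tau^*(\beta)\,(W^*_\sigma(\beta)-1).$$
We use a dispersion argument. The element $\theta=\sqrt{-7}$ satisfies
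$\tau\theta=\theta$ and $\sigma\theta=-\theta$. In particular $W_\tau^*$ is
invariant under $\beta\mapsto\beta+\theta$. Put $J=\lfloor HQ^{-1/12}\rfloor$ and
$Z=W_\sigma-1$. Translating $\beta$ by $j\theta$, where $1\le j\le J$, changes
$\Sigma$ by an amount $\lesssim R^5J$. Average over $j$, apply~(\ref{eq:star}),
and then apply the Cauchy--Schwarz inequality. This gives
\begin{equation}\label{eq:disp}
\Sigma\lesssim R^5J+R^5Y+R^3J^{-1}D^{1/2},\qquad
D=\sum_{\beta\in\C'}\ \sum_{1\le j,j'\le J}Z(\beta+j\theta)Z(\beta+j'\theta).
\end{equation}

We evaluate $D$ in the lattice $\Of\times\Z^2$, of rank $8$. For
$\m,\m'\in\M_\sigma$, the two divisibility conditions occurring in
$W_\sigma(\beta+j\theta)W_\sigma(\beta+j'\theta)$ define a coset of
$$\Lambda_{\m,\m'}=\{(\beta,j,j'):\beta+j\theta\in\Lambda_\m,\
\beta+j'\theta\in\Lambda_{\m'}\}.$$
This lattice has index $\Nm\m\cdot\Nm\m'$, whether or not $\m$ and $\m'$ are
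coprime. Indeed $\theta-\sigma\theta=2\theta$ is prime to $\m\m'$, so for given
$\beta$ the conditions specify exactly one class of $j$ modulo $\Nm\m$ and one
class of $j'$ modulo $\Nm\m'$.

Among the points $(\beta,j,j')$ of $B(Y)$, there are $O(Y^3)$ for which one of
$\beta+j\theta$, $\beta+j'\theta$ lies in $K^\sigma=\Q$. There are $O(Y^2)$ for
which both do, since then $j=j'$. As $|\M_\sigma|\ll Q^{89}=Y^3$, the divisor bound
yields
$$\sum_{\m,\m'}|\Lambda_{\m,\m'}\cap B(Y)|\lesssim
Y^8+|\M_\sigma|Y^3+|\M_\sigma|^2Y^2\ll Y^8.$$
By Lemma~\ref{lem:lattice}, the sum of
$W_\sigma(\beta+j\theta)W_\sigma(\beta+j'\theta)$ therefore equals
$\mathrm{vol}(\C'\times[1,J]^2)/\det\Of$, up to an error $\lesssim R^7Y$. The same
argument, with $\m$ or $\m'$ or both replaced by the unit ideal, gives the same
asymptotic when one or both factors are replaced by $1$. The four main terms in
$D$ cancel, so $D\lesssim R^7Y$. Substituting in~(\ref{eq:disp}) gives
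$\Sigma\lesssim\Delta^{O(1)}H^6Q^{-1/12}$, as required.
\end{proof}

\begin{prop}\label{prop:mix}
Let $\nu=\lfloor\Delta^{1/n}\rfloor$. There are prime elements
$\delta_1,\ldots,\delta_\nu$ of $\Of$, with $|\delta_j|\le\Delta\le\Nm\delta_j$,
such that
$$\sum_{\alpha\in B(H)\cap\Of}\big(\Av_jW^{\delta_j}(\alpha)-1\big)^2\lesssim
H^n\nu^{-1/2}.$$
\end{prop}

\begin{Proof}
\end{Proof}
\begin{proof}
Every ideal has a generator $\delta$ with $|\delta|\ll(\Nm\delta)^{1/n}$. So there
are $\gg\Delta^n/\log\Delta$ prime elements with $|\delta|\le\Delta\le\Nm\delta$.
A hyperplane contains $O(\Delta^{n-1})$ of them, and
$\nu^{n-1}\Delta^{n-1}=o(\Delta^n/\log\Delta)$. We can therefore choose the
$\delta_j$ one at a time so that any $n$ of them are linearly independent.

Let $G$ be the function on $\Of$ equal to $\Av_jW^{\delta_j}-1$ on $B(H)$ and to
zero elsewhere. Put $L=\lfloor H/\Delta\rfloor$, and define operators on
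$\ell^2(\Of)$ by $A_j\phi(\alpha)=\Av_{1\le t\le L}\phi(\alpha+t\delta_j)$. Since
$W^{\delta_j}$ is invariant under translation by $\delta_j$, and $A_jG$ is
supported in $B(2H)$, we have
\begin{equation}\label{eq:G}
\|G\|^2=\Av_j\langle G,W^{\delta_j}-1\rangle
=\Av_j\langle A_jG,W^{\delta_j}-1\rangle
\lesssim H^{n/2}\big(\Av_j\|A_jG\|^2\big)^{1/2}.
\end{equation}
For $x_1,\ldots,x_\nu\in[0,1]$ one has
$$\sum_jx_j\le n-1+\sum_{|I|=n}\ \prod_{j\in I}x_j,$$
where $I$ runs over subsets of $\{1,\ldots,\nu\}$. Indeed, both sides are affine in
each variable, and the inequality is clear when every $x_j$ is $0$ or $1$. The
$A_j$ are Fourier multipliers of modulus at most one, so Plancherel's theorem
gives
$$\sum_j\|A_jG\|^2\le(n-1)\|G\|^2+\sum_{|I|=n}\|A_IG\|^2,\qquad
A_I=\prod_{j\in I}A_j.$$
The $\delta_j$ with $j\in I$ span a subgroup of index $O(\Delta^n)$. Each value of
$L^nA_IG$ is the sum of $G$ over the intersection of a coset of this subgroup with
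a convex subset of $B(H)$. By Lemma~\ref{lem:mean},
$A_IG\ll\Delta^nQ^{-1/13}$ pointwise. Also $A_IG$ is supported in $B((n+1)H)$, and
trivially $\|G\|^2\lesssim H^n$. Hence
$$\sum_j\|A_jG\|^2\lesssim H^n\big(1+\nu^n\Delta^{2n}Q^{-2/13}\big)\ll H^n,$$
and the proposition follows from~(\ref{eq:G}).
\end{proof}

\section{Cancellation along lines}\label{sec:lines}

We keep the notation of Section~\ref{sec:weights}. From now on $\Av_t$ denotes the
average over the integers $1\le t\le Q^3$. The first lemma is an instance of the
$q$-analogue of van der Corput's method, due to Heath-Brown \cite{HB} and to
Graham and Ringrose \cite{GR}.

\begin{lemma}\label{lem:vdc}
Fix $b\ge0$. For $0\le j\le b$, let $\ell_j$ be a prime with $Q<\ell_j\ll Q$, let
$\chi_j$ be a character of order $p$ modulo $\ell_j$, and let
$k_j\in\Z/\ell_j$. Suppose that $(\ell_j,k_j)\ne(\ell_0,k_0)$ for all $j\ge1$. Then
$$\Av_t\prod_{j=0}^b\chi_j(t+k_j)\ll_bQ^{-1/2^{b+1}}.$$
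\end{lemma}

\begin{proof}
Let $\phi$ and $\psi$ be functions on $\Z$ bounded by $1$, where $\phi$ has period
$\ell\ll Q$. Shift $t$ by $\ell u$, average over $1\le u\le Q$, and apply the
Cauchy--Schwarz inequality. This gives
$$|\Av_t\phi(t)\psi(t)|^2\ll Q^{-1}+\Av_{u,u'}\big|\Av_t\psi(t+\ell u)
\overline{\psi(t+\ell u')}\big|.$$
Renumber so that $\ell_1,\ldots,\ell_a$ are the moduli different from $\ell_0$,
and let $\phi_0$ be the product of the factors of modulus $\ell_0$. Apply the
inequality with $\ell=\ell_1,\ldots,\ell_a$ in turn. The $2^a$th power of our
average is then
$$\ll Q^{-1}+\Av_{(u_{j,0},u_{j,1})_{j\le a}}\Big|\Av_t\prod_{w\in\{0,1\}^a}
\phi_0^{(w)}\Big(t+\sum_{j=1}^a\ell_ju_{j,w_j}\Big)\Big|,$$
where each $\phi_0^{(w)}$ is $\phi_0$ or its complex conjugate.

The inner product consists of $O(1)$ shifted characters modulo $\ell_0$. The shift
$k_0+\sum\ell_ju_{j,0}$ differs from the other shifts with $w=0$, by hypothesis.
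It agrees modulo $\ell_0$ with a given shift having some $w_j=1$ for at most one
value of $u_{j,1}$, once the other variables are fixed. So, outside a proportion
$O(1/Q)$ of the choices of the $u$'s, one shift occurs exactly once. Weil's bound
(\cite{IK}, Theorem~11.23) then shows that the mean of the product over a period
is $O(Q^{-1/2})$. The average $\Av_t$ differs from this mean by $O(Q^{-2})$.
\end{proof}

The second lemma removes the factors of large modulus. Its proof combines the
trace method with a tensor power argument.

\begin{lemma}\label{lem:graph}
Consider a finite bipartite multigraph without isolated vertices, with vertex
classes $U$, $V$ and edge set $\E$. Write $u(e)$, $v(e)$ for the ends of an edge
$e$. Let $\E'\subset\E$ be coloured so that, at every vertex $w$, at most
$\deg(w)/P$ edges of $\E'$ have any one colour; degrees are taken in $\E$. Let
$\psi_e$ $(e\in\E')$ and $\phi_w$ $(w\in U\sqcup V)$ be functions of $t$ bounded
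by $1$. Suppose that
$$\Big|\Av_t\prod_{j=1}^k\psi_{e_{2j-1}}(t)\overline{\psi_{e_{2j}}(t)}\Big|\le\xi$$
whenever some colour occurs exactly once in the list
$e_1,\ldots,e_{2k}\in\E'$. Then, for every integer $s\ge1$,
$$\sum_{e\in\E'}\big|\Av_t\psi_e(t)\phi_{u(e)}(t)\phi_{v(e)}(t)\big|^{2s}
\ll_k|\E|\,|U|^{1/2k}\,(P^{-k}+\xi^{2s})^{1/2k}.$$
\end{lemma}

\begin{proof}
For a function $\psi$ and $\mathbf t=(t_1,\ldots,t_{2s})$, put
$\tilde\psi(\mathbf t)=\prod_{i=1}^s\psi(t_i)\overline{\psi(t_{s+i})}$. Let
$A(\mathbf t)$ be the $U\times V$ matrix with entries
$$A(\mathbf t)_{uv}=(\deg u\,\deg v)^{-1/2}
\sum_{e\in\E'\text{ joining }u\text{ to }v}\tilde\psi_e(\mathbf t).$$
The vectors $(\sqrt{\deg u}\,\tilde\phi_u(\mathbf t))_u$ and
$(\sqrt{\deg v}\,\tilde\phi_v(\mathbf t))_v$ have length at most $|\E|^{1/2}$.
Expanding the $2s$th powers, we see that the sum in the lemma is at most
$$|\E|\,\Av_{\mathbf t}\|A(\mathbf t)\|\le|\E|\,
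\big(\Av_{\mathbf t}\mathrm{Trace}\,(AA^*)^k\big)^{1/2k}.$$
The averaged trace is a sum over closed walks
$w_0,e_1,w_1,\ldots,e_{2k},w_{2k}=w_0$ in $\E'$, with $w_0\in U$, of
$$\prod_{j=0}^{2k-1}\frac1{\deg w_j}\cdot
\Big|\Av_t\prod_{j=1}^k\psi_{e_{2j-1}}(t)\overline{\psi_{e_{2j}}(t)}\Big|^{2s}.$$
Call the first factor the weight of the walk. The walks of length $2k$ from a
given $w_0$, closed or not, have total weight at most $1$. So those in which some
colour occurs exactly once contribute at most $|U|\xi^{2s}$. In any other walk, at
least $k$ steps repeat an earlier colour. At such a step the available edges have
total weight at most $2k/P$. These walks therefore contribute at most
$|U|\,2^{2k}(2k/P)^k$.
\end{proof}

\begin{prop}\label{prop:weighted}
Let $m\le\Delta$, $\rho$ and $\C$ be as in Theorem~\ref{thm:linear}, and let
$\delta$ be a prime element with $|\delta|\le\Delta\le\Nm\delta$. Then, for some
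absolute constant $c>0$,
$$\sum_{\alpha\in\C\cap\Of,\ \alpha\equiv\rho\ (m)}\Phi(\alpha)W^\delta(\alpha)
\ll H^nQ^{-c}.$$
\end{prop}

\begin{proof}
Let $d$ run over the rational primes in $(Q^3,2Q^3]$. Translation by $tdm\delta$
preserves both $W^\delta$ and the congruence modulo $m$, and
$|tdm\delta|\le Q^7$. So, up to an error $\lesssim H^{n-1}Q^7$, the sum equals
$$\sum_{\alpha\in\C\cap\Of,\ \alpha\equiv\rho\ (m)}W^\delta(\alpha)\,
\Av_d\Av_t\Phi(\alpha+tdm\delta).$$
The terms with $\delta\mid\alpha$ or $d\mid\alpha$ contribute
$\lesssim H^n/\Delta$, and we discard them. Let $\E$ be the set of tuples
$e=(\alpha,d,(\m_\sigma)_{\sigma\in S})$ in which $(\alpha,d)$ is one of the
remaining pairs, $\m_\sigma\in\M_\sigma$, and
$\m_\sigma\mid\omega_\sigma(\alpha)\ne0$. Then $|\E|\lesssim H^nQ^3$. On expanding
$W^\delta$, we see that it suffices to prove
\begin{equation}\label{eq:goal}
\sum_{e\in\E}|\Av_t\Phi(\alpha+tdm\delta)|\ll H^nQ^{3-c}.
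\end{equation}

\emph{The spin on a line.} Fix $e$, and put $x=\alpha+tdm\delta$. Since
$\omega_\sigma(x)=\omega_\sigma(\alpha)$, we have
$\delta\,\sigma x\equiv-\omega_\sigma(\alpha)\pmod x$, and so
$$\leg\delta x\leg{\sigma x}x=\leg{\omega_\sigma(\alpha)}x.$$
Apply~(\ref{eq:rec}) to the first and last symbols. The Hilbert symbols are
independent of $t$, because $p^3\mid m$. The symbol $(x/\delta)=(\alpha/\delta)$ is
independent of $t$ and non-zero. The ideal $\m_\sigma$ is prime to $dm\delta$, so
we may write $(\omega_\sigma(\alpha))=\mathfrak b_\sigma\m_\sigma\mathfrak c_\sigma$,
where every prime factor of $\mathfrak b_\sigma$ divides $dm\delta$, and
$\mathfrak c_\sigma$ is prime to $dm\delta$. The residue of $x$ at a prime factor
of $\mathfrak b_\sigma$ is independent of $t$. Putting $y=\alpha/(dm\delta)$, we
conclude that
\begin{equation}\label{eq:factor}
\Phi(\alpha+tdm\delta)=C_e\,\psi_e(t)\prod_{\sigma\in S}
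\leg{y+t}{\mathfrak c_\sigma}^{c_\sigma},\qquad
\psi_e(t)=\prod_{\sigma\in S}\leg{y+t}{\m_\sigma}^{c_\sigma},
\end{equation}
where $C_e$ is independent of $t$ and $|C_e|\le1$.

\emph{The graph.} As a function of $t$, the factor
$((y+t)/\mathfrak c_\sigma)^{c_\sigma}$ depends only on the triple
$w=(\sigma,\mathfrak c_\sigma,y\bmod\mathfrak c_\sigma)$. Call this function
$\phi_w$. If $|S|=2$, we regard $e$ as an edge joining its two triples. If
$|S|=1$, we regard $e$ as an edge joining its triple to a second copy of that
triple, and we attach the constant function $1$ to the copy. In both cases the
right side of~(\ref{eq:factor}) is $C_e\psi_e\phi_{u(e)}\phi_{v(e)}$.

We have $\Nm\mathfrak c_\sigma\ll\Delta^nH^nQ^{-r_\sigma}$, and
$r_\sigma\ge15n-1$ in every case. So the number of vertices satisfies
\begin{equation}\label{eq:vertices}
|U|+|V|\ll(\Delta^nQ^{15n+1})^2=\Delta^{2n}H^nQ^2.
\end{equation}

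\emph{The colours.} Let $\q_1,\ldots,\q_r$ be the prime factors of the
$\m_\sigma$, indexed as in Section~\ref{sec:weights}. The $i$th \emph{label} of
$e$ is the pair $(\ell_i,k_i)$, where $\ell_i=\Nm\q_i$, and $k_i$ is the image of
$y$ in $\Of/\q_i=\Z/\ell_i$. Thus
$$\psi_e(t)=\prod_{i=1}^r\chi_i(t+k_i),$$
where $\chi_i$ is a character of order $p$ modulo $\ell_i$.

We claim that only $\lesssim1$ edges can have prescribed labels at $r_0$
prescribed indices. The labels leave $O(1)$ choices for the corresponding ideals
$\q_i$, so suppose that $e$ and $e'$ share both the labels and the ideals. Let
$i\in I_\sigma$ be one of the indices. Then $y\equiv y'\pmod{\q_i}$. Also
$$y-\sigma y=\frac{\omega_\sigma(\alpha)}{dm\,\delta\,\sigma\delta}\equiv0
\pmod{\q_i},$$
and likewise for $y'$. Hence $\sigma y\equiv\sigma y'\pmod{\q_i}$. It follows that
$z=d'\alpha-d\alpha'$ is divisible by both $\q_i$ and $\sigma^{-1}\q_i$. So $\Nm z$
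is divisible by an integer exceeding $Q^{2r_0}=Q^{33n+2}$. But
$\Nm z\ll(HQ^3)^n=Q^{33n}$, and therefore $z=0$. As $d$ and $d'$ are primes and
$d\nmid\alpha$, this forces $d=d'$ and $\alpha=\alpha'$. The divisor bound now
proves the claim.

Put $P=Q^{1/2r_0}$. Say that an index $i$ is \emph{crowded} for $e$ at an end $w$
if more than $\deg(w)/P$ of the edges at $w$ have the same $i$th label as $e$. For
given $w$ and $i$, at most $P$ labels can occur this often. By the claim
and~(\ref{eq:vertices}), the number of edges with at least $r_0$ crowded indices
at one of their ends is
$$\lesssim\Delta^{2n}H^nQ^2P^{r_0}=\Delta^{2n}H^nQ^{5/2}.$$
These edges make an acceptable contribution to~(\ref{eq:goal}).

Every other edge has an index that is crowded at neither end. If $|S|=2$, this is
because $r=199>2(r_0-1)$. If $|S|=1$, it is because $r=r_0$ and the two ends have
the same crowded indices. So it suffices to prove~(\ref{eq:goal}) for the set
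$\E_i$ of edges for which a given index $i$ is crowded at neither end.

Colour $\E_i$ by the $i$th label. The colouring hypothesis of
Lemma~\ref{lem:graph} holds by the definition of $\E_i$. Choose a constant $k$
with $|U|\le P^{k/2}$. Suppose that a colour occurs exactly once among
$e_1,\ldots,e_{2k}$. Primes belonging to different indices lie in disjoint
intervals, so this colour occurs exactly once among all $2kr$ labels of these
edges. Lemma~\ref{lem:vdc} shows that we may take $\xi\ll Q^{-1/2^{2kr}}$. Now
choose a constant $s$ with $\xi^{2s}\ll P^{-k}$. Lemma~\ref{lem:graph} gives
$$\sum_{e\in\E_i}|\Av_t\Phi(\alpha+tdm\delta)|^{2s}\ll|\E|\,P^{-1/4}.$$
By H\"older's inequality, $\E_i$ contributes $O(|\E|P^{-1/8s})$ to the left side
of~(\ref{eq:goal}). This proves the proposition.
\end{proof}

\begin{proof}[Conclusion of proof of Theorem~\ref{thm:linear}]
Take the directions $\delta_j$ of Proposition~\ref{prop:mix}, and write
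$$\Phi=\Av_j\Phi W^{\delta_j}-\Phi\cdot(\Av_jW^{\delta_j}-1).$$
By Proposition~\ref{prop:weighted}, the sum of the first term is $O(H^nQ^{-c})$.
By Proposition~\ref{prop:mix} and the Cauchy--Schwarz inequality, the sum of the
second is $\lesssim H^n\nu^{-1/4}$. Both bounds save a fixed power of $H$.
\end{proof}

\section{Passing to the primes}\label{sec:primes}

We use the following form of Vinogradov's sieve (\cite{FIMR}, Proposition~5.2;
see also \cite{KM}, \S2). Let $(a_{\mathfrak n})$ be a bounded sequence indexed by
the non-zero ideals of $\Of$. Suppose that, for some $\vartheta>0$,
\begin{equation}\label{eq:I}
\sum_{\Nm\mathfrak n\le X,\ \mathfrak d\mid\mathfrak n}a_{\mathfrak n}
\ll X^{1-\vartheta}
\end{equation}
uniformly in $\mathfrak d$, and
\begin{equation}\label{eq:II}
\sum_{\Nm\mathfrak a\le A}\ \sum_{\Nm\mathfrak b\le B}
v_{\mathfrak a}w_{\mathfrak b}a_{\mathfrak{ab}}
\ll_\eps(AB)^{1+\eps}\min(A,B)^{-\vartheta}
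\end{equation}
whenever $|v_{\mathfrak a}|,|w_{\mathfrak b}|\le1$. Then
$\sum_{\Nm\p\le X}a_\p\ll X^{1-c}$, where $c>0$ depends only on $\vartheta$.

Fix a positive multiple $F$ of $p^3$ and a class $\rho\in(\Of/F)^\times$. Let
$U_0\subset\Of^\times$ be a torsion-free subgroup of finite index whose elements
are $p$th powers and are congruent to $1$ modulo $F$. Then
$\Phi(u\alpha)=\Phi(\alpha)$ for $u\in U_0$. Let $\mathcal D$ be the usual
fundamental cone for $U_0$ in $(K\otimes\R)^\times$. Its elements of norm at most
$1$ form a bounded set with Lipschitz parametrisable boundary (\cite{lang},
Ch.~VI, \S3). Put
$$a_{\mathfrak n}=a_{\mathfrak n}(\rho)=
\sum_{\alpha\in\mathcal D,\ (\alpha)=\mathfrak n,\ \alpha\equiv\rho\ (F)}
\Phi(\alpha).$$

\begin{lemma}\label{lem:I}
The sequence $a_{\mathfrak n}$ satisfies~$(\ref{eq:I})$.
\end{lemma}

\begin{proof}
The elements of $\mathcal D$ of norm at most $X$ lie in $B(H)$, where
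$H\asymp X^{1/n}$. Put $\eta'=\eta/4n$. If $\Nm\mathfrak d>H^{\eta'}$, the trivial
bound $O(X/\Nm\mathfrak d)$ suffices. Otherwise, the congruence conditions on
$\alpha$ define $O(H^{\eta/4})$ classes modulo $m=F\,\Nm\mathfrak d$. Apart from
$O(H^{n-\eta'})$ lattice points near its boundary, the region of summation is a
disjoint union of $O(H^{\eta/4})$ cubes of side $H^{1-\eta'}$. Applying
Theorem~\ref{thm:linear} to each class and each cube gives the bound
$O(H^{n-\eta'}+H^{n-\eta/2})$.
\end{proof}

The bilinear estimate follows the usual pattern, as in \cite{FIMR} and \cite{KM}.

\begin{lemma}\label{lem:II}
The sequence $a_{\mathfrak n}$ satisfies~$(\ref{eq:II})$ with $\vartheta=1/6n$.
\end{lemma}

\begin{proof}
By symmetry we may assume that $A\le B$. Choose a generator in $\mathcal D$ for
each ideal. If $\alpha$ and $\beta$ are the generators of $\mathfrak a$ and
$\mathfrak b$, then $a_{\mathfrak{ab}}$ is the sum of $\Phi(u\alpha\beta)$ over
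those $u\in\Of^\times/U_0$ with $u\alpha\beta\equiv\rho\pmod F$. Fix $u$ and absorb
it into $\alpha$, and fix the classes of $\alpha$ and $\beta$ modulo $F$.
By~(\ref{eq:rec}), $\Phi(\alpha\beta)$ is then a constant multiple of
$\Phi(\alpha)\Phi(\beta)\chi_\alpha(\beta)$, where
$$\chi_\alpha(\beta)=\prod_{\sigma=\sigma_a\in S}
\leg\beta{\sigma\alpha}^{c_\sigma}\leg\beta{\sigma^{-1}\alpha}^{ac_\sigma}.$$
It therefore suffices to bound
$\Sigma=\sum_\alpha|\sum_\beta w_\beta\chi_\alpha(\beta)|$ for $|w_\beta|\le1$.

Put $k=3n$. By H\"older's inequality and the multiplicativity of $\chi_\alpha$,
$$\Sigma^k\ll A^{k-1}\Big|\sum_\gamma w'_\gamma\sum_\alpha v'_\alpha
\chi_\alpha(\gamma)\Big|.$$
Here $|v'_\alpha|=1$, $w'_\gamma\ll B^\eps$, and $\gamma$ runs over the points of
$\Of$ in a cube of side $\asymp B^3$. The Cauchy--Schwarz inequality gives
$$\Sigma^k\ll A^{k-1}B^{k/2+\eps}\Big(\sum_{\alpha,\alpha'}
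\Big|\sum_\gamma\chi_\alpha(\gamma)\overline{\chi_{\alpha'}(\gamma)}\Big|
\Big)^{1/2}.$$
The character $\chi_\alpha\overline{\chi_{\alpha'}}$ is periodic modulo the integer
$\Nm(\alpha\alpha')\le A^2$. Suppose that some rational prime divides this integer
exactly once, and let $\mathfrak l$ be the prime factor of $\alpha\alpha'$ above
it. The conjugates of $\mathfrak l$ are distinct, and so are the automorphisms
$\sigma^{\pm1}$ with $\sigma\in S$. Hence the component of the character at
$\sigma\mathfrak l$ is non-trivial for $\sigma\in S$. Its sum over a full period
vanishes, and the sum over $\gamma$ is $O(B^kA^2/B^3)=O(B^k/A)$.

For the remaining pairs, $\Nm(\alpha\alpha')$ is squarefull. There are
$O(A^{1+\eps})$ of these, and we bound their sums trivially. Altogether
$\Sigma^k\ll A^{k-1/2+\eps}B^{k+\eps}$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:equi}]
We may assume that $p^3\mid F$ and that $a$ is prime to $F$. By
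Proposition~\ref{prop:spin}, for every $\pi$ of prime norm $N\ne p$ we have
$$\leg M\pi=\psi(\pi)\Phi(\pi),$$
where $\psi$ depends only on $\pi$ modulo $p^3$, and $\Phi$ is of the form
considered in Section~\ref{sec:weights}. Indeed, for $p=3$ or $5$ the exponent of
$\sigma_2$ is $u$. For $p=7$ the exponents of $\sigma_2$ and $\sigma_3$ are $4u$
and $3u+5v$, which are not both zero modulo $7$; we let $S$ consist of the
automorphisms with non-zero exponent.

Each ideal has exactly $[\Of^\times:U_0]$ generators in $\mathcal D$. So the sum
in the theorem is
$$\frac1{[\Of^\times:U_0]}\sum_{\substack{\rho\in(\Of/F)^\times\\
\Nm\rho\equiv a\ (F)}}\psi(\rho)\sum_{\Nm\p\le X}a_\p(\rho)+O(X^{1/2}),$$
where the error accounts for primes of degree greater than one. The theorem
follows from Lemmas~\ref{lem:I} and~\ref{lem:II} and the sieve.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:rank} and~\ref{thm:class}]
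Let $N\equiv1\pmod q$ range over the primes in a fixed progression containing
infinitely many of them. There are $n$ primes $\p$ above each $N$. For any one of
them, $M_i$ is a $p$th power modulo $N$ exactly when $(M_i/\p)=1$.

By Theorem~\ref{thm:equi}, orthogonality of characters, and the prime number
theorem for progressions, $(M_1/\p)$ is equidistributed in $\mu_p$. So $M_1$ is a
$p$th power with density $1/p$. With (A) this proves Theorem~\ref{thm:rank}, and
with (B) it proves part~(ii) of Theorem~\ref{thm:class}.

When $p=7$, the same reasoning shows that the pair $((M_1/\p),(M_3/\p))$ is
equidistributed in $\mu_7\times\mu_7$. By (A) and (C), the three cases in
part~(i) are respectively: both entries are non-trivial; only the second entry is
trivial; the first entry is trivial. These account for $36$, $6$ and $7$ of the
$49$ pairs.
\end{proof}

\section{Examples}\label{sec:ex}

Let $p=7$. If $\pi\equiv1\pmod{(1-\zeta)^2}$, then the unit $u$ in the proof of
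Proposition~\ref{prop:spin} is $-1$, and the relations~(\ref{eq:seven}) are
equalities. Take $\pi=1-(1-\zeta)^2=\zeta(2-\zeta)$, which has norm $N=127$. Using
$\zeta\equiv2\pmod\pi$, one finds
$$(s_2,s_3,s_4,s_5)=(5,4,5,4).$$
Hence $\log M_1=0$ and $\log M_3=4$. So $g_7\ge2$, and $N=127$ falls under the
third case of Theorem~\ref{thm:class}(i). For $N=337$, the number $M_3$ is a
seventh power and $M_1$ is not (\cite{SS}, \S1.1). Lecouturier's counterexample
thus falls under the second case, which has density $6/49$.

Finally, Wake and Wang-Erickson (\cite{WWE}, \S1.7) computed $g_7$ for the $203$
primes $N\equiv1\pmod7$ below $10000$. They found $g_7=1$ with frequency $0.892$.
By Theorem~\ref{thm:rank}, the limiting frequency is $6/7=0.857\ldots$.

\end{document}
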